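# Quasi-isometric rigidity of Euclidean bundles over symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a noncompact simple Lie group with symmetric space $X$, and let $\mathbf R^n$ be any representation of $L$. We prove that every quasi-isometry of $\mathbf R^n\rtimes L$ coarsely permutes the cosets of $\mathbf R^n$. Consequently, every finitely generated group quasi-isometric to $\mathbf R^n\rtimes L$ maps onto a cocompact lattice in $\mathrm{Isom}(X)$ with kernel virtually $\mathbf Z^n$. This applies to the groups quasi-isometric to $\mathbf Z^n\rtimes Q$, for every action of every cocompact lattice $Q$ in a simple Lie group of higher rank. We also show that $\mathbf R^n\rtimes \mathrm{SL}_n(\mathbf R)$, $n\ge2$, is quasi-isometric to no finitely generated group.

## 1. Introduction

A quasi-isometry of the total space of a bundle is *fiber preserving* if it carries each fiber to within a uniform distance of a fiber. When all quasi-isometries have this property, a quasi-action on the total space descends to the base. One can then hope to recognize a group extension from its word metric.

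Mosher, Sageev and Whyte [MSW03], building on Farb and Mosher [FM98], carried this out when the base is a bushy tree and the fiber satisfies coarse Poincaré duality. Their argument has two halves. The fibers are preserved because the total space branches along them, and the induced quasi-action on the tree is quasiconjugate to an action.

When the base is a symmetric space, the second half is classical. The first half has been missing. The total space is now a manifold, so there is no branching to detect. Unless the monodromy is bounded, the fibers are also exponentially distorted, and the splitting theorems for products do not apply.

Theorem 1 supplies the first half for Euclidean fibers, over every irreducible symmetric space of noncompact type and for every linear representation of its Lie group.

This is also a case of the problem of recognizing lattices in Lie groups by their large scale geometry. The semisimple case was settled in the 1990s. The solvable case, begun by Eskin, Fisher and Whyte [EFW07], [EFW13] and Peng [Pen11], was recently completed in [OAI26]. As far as we know, Theorem 2 is the first such rigidity theorem for cocompact lattices in Lie groups in which a noncompact Levi factor acts nontrivially on the radical. We do not treat nonabelian radicals or Levi factors with several noncompact simple factors.

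**Contents**

1. Introduction
2. Statements of results
3. The slope of a typical flat
4. Spread maps and the proof of Theorem 1
5. Application: Finitely generated groups

## 2. Statements of results

**2.1. Theorem 1: Quasi-isometries preserve fibers.** Let $L$ be a connected noncompact simple Lie group with finite center, $K$ a maximal compact subgroup, and $X=L/K$. Let $V\cong\mathbf R^n$ be a representation of $L$ with a $K$-invariant inner product. The group $G=V\rtimes L$ acts properly and transitively on $Y=V\times X$, preserving the metric which at $(v,gK)$ is $|g^{-1}dv|^2+dx^2$. Let $p\colon Y\to X$ be the projection.

**Theorem 1 (Quasi-isometries preserve fibers).** *For each $C$ there is $C'$ with the following property. For every $(C,C)$ quasi-isometry $f\colon Y\to Y$ there is a $(C',C')$ quasi-isometry $\phi\colon X\to X$ with $d(pf(y),\phi p(y))\le C'$ for all $y\in Y$.*

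For the trivial representation this is due to Kapovich, Kleiner and Leeb [KKL98]. We therefore prove it only for nontrivial $V$.

The proof has two parts. Section 3 determines the image of a typical flat, where "typical" refers to an invariant measure on a compact space of quasi-isometries. Such measures come from Shalom [Sha04]. Their use to define slopes, the comparison of slopes by counting endpoints, and the use of Haar measure to detect height all appear in [OAI26], following the volume arguments of [EFW13]. Those papers concern amenable unimodular groups, where one measure serves both a map and its inverse. Here $Y$ is nonamenable. We obtain the missing inequality from Fourier analysis along the fibers and a closed form of degree equal to the rank of $X$.

Section 4 passes from typical points to all points. It shows that a Busemann function of $pf$ satisfies a coarse sub-mean-value inequality on each fiber.

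**2.2. Application: Quasi-isometric rigidity.**

**Theorem 2 (Groups quasi-isometric to $\mathbf R^n\rtimes L$).** *If a finitely generated group $\Gamma$ is quasi-isometric to $V\rtimes L$, there is an exact sequence*
$$1\to\Gamma_0\to\Gamma\to Q\to1$$
*with $\Gamma_0$ virtually $\mathbf Z^n$ and $Q$ a cocompact lattice in $\mathrm{Isom}(X)$. If $V$ is nontrivial, then each finite index subgroup $\mathbf Z^n<\Gamma_0$ has finite index in its centralizer in $\Gamma$.*

For trivial $V$ this is a theorem of Kleiner and Leeb [KL01], extended to hyperbolic bases by Margolis [Mar22]. Whyte [Why10] proved rigidity for $\mathbf Z^n\rtimes\mathrm{GL}_n(\mathbf Z)$, where the base is a nonuniform lattice. Margolis [Mar21] extended the fiber preservation theorem of [MSW03] to bases with infinitely many ends.

Theorem 2 applies, for instance, to cocompact lattices in the Poincaré group $\mathbf R^4\rtimes\mathrm{SO}(3,1)$. In higher rank it applies to every split extension.

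**Corollary 3.** *Let $X$ have rank at least $2$, and let a cocompact lattice $Q_0<\mathrm{Isom}(X)$ act on $\mathbf Z^n$ by automorphisms. Then every finitely generated group quasi-isometric to $\mathbf Z^n\rtimes Q_0$ fits into an exact sequence as in Theorem 2.*

**2.3. Application: Lie groups with no discrete model.** Eskin, Fisher and Whyte [EFW07] asked which Lie groups are quasi-isometric to finitely generated groups. We answer this for the volume preserving affine groups.

**Corollary 4.** *For $n\ge2$, no finitely generated group is quasi-isometric to $\mathbf R^n\rtimes\mathrm{SL}_n(\mathbf R)$.*

## 3. The slope of a typical flat

### 3.1. Preliminaries

Replace $L$ by its image in $\mathrm{SL}(V)$. Write $o$ for the base point of $X$ or $Y$. Let $A=\exp\mathfrak a$ be a maximal split torus such that $Ao$ is a flat; we may assume it acts on $V$ by symmetric matrices. Let $r=\dim\mathfrak a$, let $W$ be the Weyl group, and let $\mathfrak a^+$ be a closed Weyl chamber. Put $a^H=\exp H$. Let $H_0\in\mathfrak a^+$ be the unit vector equidistant from the walls, and put $a_t=a^{tH_0}$.

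Let $N$ be the unipotent group of the *negative* roots, and set $U=VN$, $S=UA$. The solvable group $S$ acts simply transitively on $Y$, and we identify them. Define the *height* by $\mathrm{ht}(ua^H)=H$; it factors through $X$. Define $\kappa(y)\in\mathfrak a^+$ by $p(y)\in Ka^{\kappa(y)}o$.

Write $V=V_0\oplus V_1$, where $V_0$ is trivial and $V_1$ is a sum of nontrivial irreducible representations $V^i$. Let $\lambda_i$ be the highest weight of $V^i$, and put $s_i=\lambda_i(H_0)$. As $L$ is simple, $\lambda_i>0$ on $\mathfrak a^+-\{0\}$. Write $V_1=E\oplus V'$, where $E$ is the sum of the highest weight spaces of the $V^i$, and $V'$ is the sum of their other weight spaces. Then $U'=V'N$ is normal in $S$, with complement $EV_0A$.

The map $u\mapsto s^{-1}us$ multiplies Haar measure on $U'$ by $e^{\chi(\mathrm{ht}\,s)}$. Here $\chi$ is the sum of the positive roots and the weights of $E$, so it is dominant and regular. All such sums are taken with multiplicity. Put
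$$h(H)=\sum_{\mu\text{ weight of }V}\max(\mu(H),0),\qquad \delta(H)=\sum_{\alpha>0}\max(\alpha(H),0).$$
The weights sum to zero, so $h$ is a polyhedral norm. Its linear isometries form a finite group containing the irreducible reflection group $W$. Hence **every linear isometry of $h$ is orthogonal**.

The letters $c,C$ denote positive constants which may change from line to line. For $\Sigma\subset Y$, let $\#\Sigma$ be the least number of unit balls covering $\Sigma$. Quasi-isometries preserve this number up to a constant factor. For $\rho\ge1$ put
$$B(\rho)=\{vna^H: |v|\le e^\rho,\ \|n\|\le e^\rho,\ |H|\le\rho\}.$$
The metric ball of radius $\rho$, and the sets $B(\rho)^{-1}$ and $B(\rho)^2$, lie in $B(C\rho)$. Also $\#B(\rho)\le e^{C\rho}$. Since $V_1$ and $N$ are exponentially distorted, an element of $B(\rho)$ with no $V_0$ component has length at most $C\rho$.

Let $U_1$ and $N_1$ be fixed balls about the identity in $U$ and $N$. The measure of $U_1\cap a^HU_1a^{-H}$ is comparable to $e^{-h(H)-\delta(H)}$. So if $\Sigma\subset U_1$ has at least half the measure of $U_1$, then
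$$\#(\Sigma a^H)\ge ce^{h(H)+\delta(H)},\qquad \#\big(B(\rho)a^HB(\rho)\big)\le e^{h(H)+\delta(H)+C\rho}.\tag{1}$$

### 3.2. Setup

As $Y$ is contractible and homogeneous, each quasi-isometry is uniformly close to a Lipschitz map. Fix a constant $C_0$. Let $\mathcal Q$ be the space of pairs $(f,\bar f)$ of $C_0$-Lipschitz self-maps of $Y$ whose two composites are within $C_0$ of the identity. Give it the topology of locally uniform convergence. We usually suppress $\bar f$.

The subspace $Z=\{f:f(o)=o\}$ is compact. The group $S$ acts on $Z$ on the right by recentering:
$$f_s(x)=f(s)^{-1}f(sx).$$
The next lemma is a standard form of sublinear tracking.

**Lemma 5 (Slopes).** *Let $\nu$ be an ergodic invariant probability measure on $Z$, for either $VA$ or $S$. There is a linear map $D\colon\mathfrak a\to\mathfrak a$, the* slope *of $\nu$, such that for almost every $f$ there is $u_f\in U$ with*
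$$f(a^H)\in u_f\,a^{DH}B(o(|H|))\quad\text{as }H\to\infty.$$

*Proof.* Apply Birkhoff's theorem to the cocycle $\mathrm{ht} f(a^H)$ in rational directions. Parallel lines give the same limit, so the limit is the conditional expectation on the $A$-invariant sets. It is therefore linear in $H$. By the Lipschitz condition, $\mathrm{ht} f(a^H)=D_fH+o(|H|)$.

The function $D_f$ is invariant under the centralizer of $A$. By Mautner's lemma it is also invariant under the nonzero weight spaces of the acting group. So it equals a constant $D$ almost everywhere.

Write $f(a^H)=u(H)a^{\mathrm{ht} f(a^H)}$ for $H$ in a lattice of $\mathfrak a$. Call a $U$-valued function $w$ *tame* if $a^{-DH}w(H)a^{DH}\in B(o(|H|))$. Tame functions form a group, and the increments $u(H)^{-1}u(H+H')$ are tame for fixed $H'$.

Let $U^{(j)}$ be the lower central series of $U$. Suppose that, after multiplication on the left by a constant, $u=zw$ with $w$ tame and $z$ valued in $U^{(j)}$. Then $z$ has tame increments. So its weight $\mu$ component $z_\mu$ in $U^{(j)}/U^{(j+1)}$ has increments of size at most $e^{\mu(DH)+o(|H|)}$.

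If $\mu\circ D=0$, then $z_\mu$ grows subexponentially. Otherwise, sum the increments in a direction where $\mu\circ D<0$. This shows that $z_\mu(H)$ differs from a constant by at most $e^{\mu(DH)+o(|H|)}$. We may thus replace $j$ by $j+1$, and induction finishes the proof. $\square$

The rest of this section proves the following.

**Proposition 6 (Typical slopes).** *If $\nu$ is $S$-invariant and ergodic, then $DH_0=H_0$.*

### 3.3. A closed form which detects a flat

The next construction is related to Klingler's volume cocycle [Kli03].

**Lemma 7.** *There is a smooth closed $r$-form $\omega$ on $X$, with bounded derivatives of all orders, such that $|\omega|(x)\le Ce^{-cd(o,x)}$ and $\int_{Ao}\omega\ne0$.*

*Proof.* Each chamber $\eta$ at infinity has an $\mathfrak a$-valued Busemann function, a translate of $\mathrm{ht}$. Let $\Omega_\eta$ be the pullback under it of the volume form of $\mathfrak a$. With $\eta_0$ the chamber fixed by $N$, put
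$$\omega_0=\sum_{w\in W}\det(w)\,\Omega_{w\eta_0}.$$
This closed form restricts on $Ao$ to $|W|$ times the volume form. We claim that
$$|\omega_0|(go)\le C\|\mathrm{Ad}(g^{-1})H_0\|^{-c}.\tag{2}$$

The left side is a semialgebraic function of $\mathrm{Ad}(g^{-1})H_0$. So by Łojasiewicz's inequality it suffices to show that it tends to $0$ as $d(o,g^{-1}Ao)\to\infty$. Pass to a subsequence along which $g^{-1}w\eta_0\to\eta_w$ for each $w$. Then $\sum\det(w)\eta_w$ is a top dimensional cycle of the Tits building. No two of its chambers are opposite, for otherwise the flats $g^{-1}Ao$ would converge. By the Solomon–Tits theorem such a cycle is zero. Thus $\sum\det(w)\Omega_{\eta_w}=0$, proving (2).

Let $g=\exp(e^{-M}F)$, where $F$ has a nonzero component in every root space, and put $\|H\|=\max_\alpha|\alpha(H)|$. By (2), for large $M$,
$$|g_*\omega_0|(a^Ho)\le C(1+e^{\|H\|-M})^{-c}.$$
On the set $\|H\|\le M-\sqrt M$, the element $a^{-H}ga^H$ tends uniformly to $1$. Hence $\int_{Ao}g_*\omega_0>0$ for large $M$. By dominated convergence this persists in a neighborhood of $g$.

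Let $\omega$ be the average of $g_*\omega_0$ over that neighborhood. For $x=g_1o$, the function $g\mapsto\mathrm{Ad}(g_1^{-1}g)H_0$ lies in a fixed finite dimensional space of analytic functions, and has norm at least $ce^{cd(o,x)}$ there. A small negative power of the absolute value has bounded integral over the unit sphere of such a space. So (2) gives the required decay. $\square$

### 3.4. Escaping sectors

For a frequency $\xi\in V_1^*-\{0\}$ and $x=go$, put $|\xi|_x=|\xi\circ g|$. If $\eta$ is the chamber at infinity of the sector $ga^{\mathfrak a^+}o$, then $E_\eta=gE$ depends only on $\eta$.

Call a simplex of the Tits building *$\xi$-good* if it is a face of a chamber $\eta$ with $\xi|E_\eta\ne0$. Good chambers exist, because the spaces $E_\eta$ span $V_1$. Along the cone over a $\xi$-good simplex, $|\xi|_x$ grows exponentially.

We fill cycles by coning to a generic chamber; compare [LY21].

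**Lemma 8.** *Every finite complex of $\xi$-good simplices of dimension at most $r-2$ is null-homotopic in a finite complex of $\xi$-good simplices.*

*Proof.* Let $\tau$ be one of its simplices and $P_\tau$ its stabilizer. For $\eta$ in the open $P_\tau$-orbit of chambers, let $C(\tau,\eta)$ be the smallest convex subcomplex containing $\tau$ and $\eta$. It lies in a half apartment and contains a chamber, so it is contractible.

Its chambers are the values at $\eta$ of finitely many $P_\tau$-equivariant maps. The image of each map is a $P_\tau$-orbit. The closure of this orbit contains the unique closed orbit, namely the chambers containing $\tau$. So the image contains a good chamber.

The identity component of $P_\tau$ is transitive on each of these orbits. By analyticity, all chambers of $C(\tau,\eta)$ are good for an open dense set of $\eta$. Choose one $\eta$ which works for all $\tau$. The contractible carrier $\tau\mapsto C(\tau,\eta)$ carries both the inclusion and a constant map. $\square$

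Fix a cocompact lattice $\Lambda<L$. To each tuple $(q_0,\dots,q_j)$ in $\Lambda$ of diameter at most a given constant, with $j\le r-1$, we assign a real $j$-chain $b_\xi(q_0,\dots,q_j)$ of the Tits building, with these properties:

- The assignment is a $\Lambda$-equivariant chain map preserving augmentations.
- For each tuple, only finitely many simplices occur as $\xi$ varies. Their coefficients are smooth in $\xi\neq0$ and homogeneous of degree zero.
- Each simplex is $\xi$-good for every $\xi$ in the support of its coefficient.

To construct these, use induction on $j$, and treat one tuple in each of the finitely many orbits. The prescribed boundary, near a given $\xi_0$, lies in a finite $\xi_0$-good complex. Lemma 8 gives a linear filling operator there, and its simplices remain good near $\xi_0$. Combine these operators by a partition of unity on the sphere.

### 3.5. Recurrence of fibers

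Fix an ergodic $S$-invariant $\nu$. On $\mathcal Q$ there are commuting proper actions of $S$ and $G$:
$$s\cdot(f,\bar f)\cdot g=(g^{-1}fs^{-1},\,s\bar fg).$$
They satisfy $f\cdot f(s)=s\cdot f_s$. Since $G$ is unimodular, the image of $\nu\times\mathrm{Haar}$ under $(f,g)\mapsto f\cdot g$ is a Radon measure invariant under both.

Let $\mathcal Z=V\backslash\mathcal Q$, with the quotient measure $m$. It is invariant under $G$ on the right. It is invariant under $NA$ on the left, because $NA$ preserves volume on $V$. The map
$$P\colon\mathcal Z\to X,\qquad P[f]=p\bar f(o),$$
is proper and $NA$-equivariant. The sets $F_\rho=\{d(o,P)\le\rho\}$ have measure at most $Ce^{C\rho}$.

**Lemma 9 (Recurrence).** *$L^2(\mathcal Z)$ contains a nonzero vector invariant under the right action of $V_1$.*

*Proof.* Suppose not.

*Step 1: A majorant.* Let $\varphi=e^{-c_1d(o,P)}$, with $c_1>0$ small. Let $\theta_j$ be the probability measure on $V_1$ with density proportional to $(1+2^{-j}|w|)^{-\dim V_1-1}$. For $j\ge0$ define
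$$\Phi_j(z)=\int_{\mathfrak a^+}\int_K\int_{V_1}\varphi(z\cdot wka^{H'})\,d\theta_j(w)\,dk\,dH'.$$
For $g$ in a compact subset of $G$, we have, uniformly in $j$,
$$\Phi_j(z\cdot g)\le C\Phi_j(z).\tag{3}$$
Indeed, bounded affine maps change $\theta_j$ by a bounded factor. For bounded $g\in L$, the Iwasawa decomposition gives $gk=k'b$, where $k'$ has bounded density and $a^{-H'}ba^{H'}$ is bounded.

Fix a large $F=F_{\rho_0}$. For every $g\in G$,
$$m(a^HFg\cap F_\rho)\le Ce^{C\rho-c|H|}.\tag{4}$$
To see this, translate on the left by elements of $N_1$. This produces $ce^{\delta(H)}$ disjoint translates of $a^HF$, while keeping $F_\rho$ inside $F_{\rho+C}$. Translating instead by $a^HN_1a^{-H}$ keeps $a^HF$ inside $a^HF_{\rho_0+C}$. It produces $ce^{\delta(-H)}$ translates of $F_\rho$, with multiplicity at most $Ce^{C\rho}$. Since $\delta(H)+\delta(-H)\ge c|H|$, we get (4).

Since $V$ is amenable, the representation of $G$ on $L^2(\mathcal Z)$ is weakly contained in $L^2(\mathcal Q)$. Since $G$ acts properly on $\mathcal Q$, the restriction to $L$ is tempered. By [CHH88], the matrix coefficients of $K$-invariant unit vectors are at most $Ce^{-c|H'|}$ at $a^{H'}$.

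Let $\epsilon_j$ be the $L^2$ norm of the $\theta_j$-average of $1_F$. By our assumption and the mean ergodic theorem, $\epsilon_j\to0$. We have
$$\int_{a^HF}\int_K\int_{V_1}1_{F_\rho}(z\cdot wka^{H'})\,d\theta_j\,dk\,dm\le C\min\big(1,\ e^{C\rho-c|H|},\ \epsilon_je^{C\rho-c|H'|}\big).$$
Take a geometric mean with small exponents on the last two terms. Sum against $e^{-c_1\rho}$ and integrate over $H'$. Using (3) and $f\cdot f(a^H)=a^H\cdot f_{a^H}$, we obtain
$$\int\Phi_j\big([f]\cdot f(a^H)\big)\,d\nu\le C\int_{a^HF}\Phi_j\,dm\le C\epsilon_j^{\,c}e^{-c|H|}.\tag{5}$$

*Step 2: A horizontal sheet.* Fix a typical $f$, and abbreviate $\Phi_j([f]\cdot y)$ to $\Phi_j(y)$, and likewise for $\varphi$. Let $v$ be the $V_1$-coordinate of $u_f$. Let $\sigma(H)$ be the point $f(a^H)$ with its $V_1$-coordinate replaced by $v$.

Then $\sigma$ is a Lipschitz map into the slice $\{v\}\times V_0\times X$. By Lemma 5, $d(\sigma(H),f(a^H))=o(|H|)$. Triangulate $\mathfrak a$ periodically, with ordered vertices. By (3) and (5), for almost every $f$ the sums
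$$\sum_{H\text{ a vertex}}\Phi_j(\sigma(H))\tag{6}$$
are finite and tend to zero along a subsequence of $j$.

Mollify $p\bar f$, moving it a bounded distance, so that its derivatives of all orders are bounded. Let $\alpha$ be the pullback of $\omega$ under the resulting map. By interpolation, each derivative of $\alpha$ is bounded by a multiple of $\varphi$. The point $p\bar f\sigma(H)$ is within $o(|H|)$ of $a^Ho$. So the geodesic homotopy and Lemma 7 give
$$\int_\sigma\alpha=\int_{Ao}\omega\ne0.\tag{7}$$
We will bound this integral by a constant times (6).

*Step 3: Frequencies.* For $\psi\in C_c^\infty(V_1^*)$, put $\alpha_\psi=\int\check\psi(w)\,w^*\alpha\,dw$, where $w\in V_1$ acts by left translation. Let $y=\sigma(H)$ be a vertex of the sheet, and put $x=p(y)$. Call $\psi$ a *piece of order $j$* at $x$ if it is supported where $|\xi|_x\asymp2^{-j}$, and has bounded derivatives of each order after rescaling by $2^j$.

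For such a piece, $|\check\psi|$ is bounded by a multiple of $\theta_j$ in the frame $y$. So $|\alpha_\psi|$ is everywhere bounded by a multiple of the corresponding average of $\varphi$.

Now consider a point at distance $d$ along a cone, based near $y$, over a simplex that is good on the support of $\psi$. Integrate by parts $M$ times, using the Laplacian of the fiber through that point. This improves the bound by the factor
$$C_M(2^je^{-cd})^{2M}e^{Cd}.\tag{8}$$
The last term comes from taking $\dim V_1+1$ derivatives of the symbol, and its exponent is independent of $M$. Thus $\alpha_\psi$ decays faster than every exponential along the cone.

By a *cell* we mean a simplex of the sheet, or the union of the cones from its points over a simplex of the Tits building. All cells lie in our slice. Consider finite sums $\Delta=\sum\psi_l\Delta_l$ of cells, where $\psi_l\in C_c^\infty(V_1^*-\{0\})$ and each cone is good on the support of its coefficient. Put
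$$\langle\Delta\rangle=\sum_l\int_{\Delta_l}\alpha_{\psi_l}.$$

If $\Delta(\xi)$ is a locally finite cycle for each $\xi$, then $\langle\Delta\rangle=0$. Indeed, a partition of unity and a choice of basis reduce us to $\psi$ times a fixed good cycle. We may also assume $\psi(\xi)=i\xi(u)\psi'(\xi)$ for some $u\in V_1$ and some $\psi'$ with the same support. Regarding $u$ as a Killing field, we have $\alpha_\psi=\pm d(\iota_u\alpha_{\psi'})$. The length of $u$ grows at most exponentially, so Stokes' theorem applies.

*Step 4: Pushing the sheet to infinity.* Choose a Haar random coset of $\Lambda$ in $L$, and transport the chains $b_\xi$ to it. Label a vertex of the sheet, with $NA$-part $g$, by the point $q$ of the coset for which $g^{-1}q$ lies in a fixed bounded fundamental domain. For a simplex $\tau$ with labels $q_0,\dots,q_l$, where $l\le r-1$, put
$$\Pi\tau=\sum_{i=0}^l\pm\,\tau_{[0,i]}\times\mathrm{Cone}\,b_\xi(q_i,\dots,q_l).$$
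This is the Alexander–Whitney map followed by coning. With the usual signs, $\partial\Pi+\Pi\partial=\mathrm{Id}$. Thus $\tau-\Pi\partial\tau$ is a cycle for every $r$-simplex $\tau$ and every $\xi$.

In the frame $q_0$, only finitely many chambers and coefficient functions occur. As $g^{-1}q_0$ is Haar distributed, each of these chambers has bounded density as seen from $y$. So Step 3 gives, for a piece $\psi$ of order $j$ and an $(r-1)$-simplex $\tau$ near $y$,
$$\mathbf E\,|\langle\psi\Pi\tau\rangle|\le\begin{cases}C\Phi_j(y),&j\ge0,\\ C2^j\Phi_0(y),&j<0.\end{cases}\tag{9}$$
The expectation is over the coset. For $j<0$ we used (8), together with $\theta_j\le C2^{|j|\dim V_1}\theta_0$.

Fix $j\ge0$ and a bump function $\zeta$ equal to $1$ near $0$. Put $\zeta_\tau(\xi)=\zeta(2^j|\xi|_{q_0o})$. For an $(r-1)$-simplex define $\beta(\tau)=\langle(1-\zeta_\tau)\Pi\tau\rangle$, by summing over dyadic pieces. By Step 3, for an $r$-simplex $\tau$,
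$$\int_\tau\alpha=\beta(\partial\tau)+\int_\tau\alpha_{\zeta_\tau}+\sum_{\tau'\subset\partial\tau}\pm\big\langle(\zeta_{\tau'}-\zeta_\tau)\Pi\tau'\big\rangle.$$
Each $\zeta_{\tau'}-\zeta_\tau$ is a piece of order $j$, and the kernel of $\zeta_\tau$ is bounded by a multiple of $\theta_j$. So the last two terms have expected size at most $C\Phi_j(y)$. By (9), also $\mathbf E|\beta|\le C\sum_{i=0}^j\Phi_i(y)$.

Sum over a large cube. The boundary terms tend to zero as the cube grows, because the sums (6) converge. Hence $|\int_\sigma\alpha|$ is at most $C$ times (6), for every $j$. This contradicts (7). $\square$

### 3.6. Proof of Proposition 6

For $u\in U_1$, the map $f_u$ has law $\nu$, and $f(ua^{tH})=f(u)f_u(a^{tH})$. So for some $f$, and for half of the $u$, this point lies in $B(o(t))a^{tDH}B(o(t))$. By (1),
$$(h+\delta)\circ D\ge h+\delta.\tag{10}$$

Next we prove that
$$h\circ D\le h.\tag{11}$$

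Consider the points $z\in\mathcal Z$ with the following property: for every centered ellipsoid $\mathcal E\subset V_1$, the averages over $z\cdot\rho\mathcal E$ converge, as $\rho\to\infty$, to one probability measure $m_z$. This set is invariant under $G$ and $NA$, and $z\mapsto m_z$ is equivariant. It has positive measure, by Lemma 9 and the pointwise ergodic theorem. By ergodicity it contains $[f]$ for $\nu$-almost every $f$. Thus we have $V_1$-invariant probability measures $m_f$ with
$$m_f\cdot f(s)=s\cdot m_{f_s}\qquad(s\in NA).$$

Fix $H$ and an integer $M$, and put $t_i=it/M$ for $0\le i\le M$. By invariance of $\nu$, there is $\rho$ such that for every large $t$ we can choose $f$ with two properties. First, it satisfies the conclusion of Lemma 5 at $tH$, with $u_f$ bounded. Second, with $m_f$-probability at least $1/2$, a point $z$ satisfies
$$d\big(P(z\cdot f(a^{t_iH})),\,a^{t_iH}o\big)\le\rho\quad\text{for all }i.\tag{12}$$

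The image of the unit ball of $V_1$ under the linear part of $f(a^{tH})$ contains a $1$-separated set of $e^{th(DH)-o(t)}$ vectors $u$. As $m_f$ is $V_1$-invariant, there is $z=[f_1]$ such that $z\cdot u$ satisfies (12) for half of these vectors.

For such $u$, consider the Lipschitz path $s\mapsto\bar f_1(uf(a^{sH}))$, for $0\le s\le t$. All these paths end within a bounded distance of one point. They start over a bounded set, and their projections stay within $Ct/M$ of $a^{sH}o$. So the $V$-coordinates of their starting points lie in a box with sides $Cte^{Ct/M}e^{t\max(\mu(H),0)}$. Counting starting points gives $h(DH)\le h(H)+C/M$. This proves (11).

Comparing volumes of unit balls, (10) gives $|\det D|\ge1$ and (11) gives $|\det D|\le1$. So both (10) and (11) are equalities. Thus $D$ preserves $h$ and is orthogonal. It also preserves $\delta$, whose zero set is $-\mathfrak a^+$. Therefore it fixes $H_0$. $\square$

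## 4. Spread maps and the proof of Theorem 1

### 4.1. Random maps

Let $R\to\infty$ along a sequence. In this section $T,\tau,\varepsilon$ are fixed positive multiples of $R$, and $f$ is a random element of $Z$ depending on $R$.

A statement involving $o(R)$ is meant to hold, for some deterministic $o(R)$, with probability tending to $1$. Since the sequences are arbitrary, a statement proved for deterministic auxiliary data also holds for random data independent of $f$.

Let $V(T)\subset V_1$ be the product of the balls of radius $e^{s_iT}$ in the $V^i$. Let $E(T)$ and $V'(T)$ be its intersections with $E$ and $V'$. Put
$$\mathcal W(T)=V(T+o(R))\,B(o(R)).$$
Up to changing the $o(R)$, this set is closed under products and inverses, and it contains $a_TB(o(R))a_{-T}$. Write $y\sim_Ty'$ if $y^{-1}y'\in\mathcal W(T)$. This implies $d(py,py')=o(R)$.

We say $f$ is *almost invariant* under a set of elements $s$ if the total variation distance between the laws of $f_s$ and $f$ tends to zero uniformly on that set. For a subgroup, we require this on each compact subset.

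We say $f$ is *$T$-spread* if for each $\gamma>0$ there is $c>0$ such that this distance is eventually at most $\gamma$ for all $s\in cV(T)$. For example, $f_u$ is $T$-spread if $u$ is independent of $f$ and has a fixed absolutely continuous law after each $V^i$ is rescaled by $e^{-s_iT}$. The property survives recentering at an independent point of $V_1N_1$.

For a subgroup $J$, say that $f$ is *$J$-typical up to time $T$* if $f_{a_{\gamma T}}$ is almost $J$-invariant for each fixed $0<\gamma<1$. Conjugation by $a_t$ contracts $N$ exponentially, and carries bounded subsets of $V_1$ into $CV(t)$. So we have the following.

- A $T$-spread map is $V_1$-typical up to time $T$.
- If it is also almost $N$-invariant, it is $V_1N$-typical up to time $T$.
- If $f$ is $T$-spread, $n$ is uniform in $N_1$, $e\in V(T)$, and these are independent, then $f_{ne}$ is $V_1N$-typical up to time $T$. Here we use that moving an exponentially small element of $N$ past $e$ creates an error in $o(1)V(T)$.

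**Lemma 10 (Averaging).** *Let $J$ be $V_1$ or $V_1N$. Let $\psi_t\colon Z\to[0,Ct]$ be a continuous subadditive cocycle over $a_t$, with $|\psi_t(f_z)-\psi_t(f)|\le C|z|$ for $z\in V_0A$. Suppose $\psi_t=o(t)$ almost everywhere for every $JV_0A$-invariant probability measure. If $f$ is $J$-typical up to time $T$, then $\sup_{t\le T}\psi_t(f)=o(R)$. The same holds for any other one-parameter subgroup of $A$.*

*Proof.* Let $\nu$ be a limit of the laws of $f_{a_s}$, with $s$ uniform in $[0,T]$. It is invariant under $J$ and $a_t$. Put $\ell=\inf_t\frac1t\int\psi_t\,d\nu$, which is also the limit as $t\to\infty$.

Every $V_0A$-translate of $\nu$ has the same value of $\ell$. Averaging over Følner sets gives a $JV_0A$-invariant measure for which $\int\psi_t\ge t\ell$ for all $t$. Hence $\ell=0$. Finally, subadditivity gives, for every $t_0$,
$$\sup_{t\le T}\psi_t(f)\le\frac1{t_0}\int_0^T\psi_{t_0}(f_{a_s})\,ds+Ct_0.$$
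Take expectations, and then let $t_0$ be large. $\square$

**Lemma 11 (Typical rays).** *If $f$ is $V_1N$-typical up to time $T$, then $\mathrm{ht} f(a_t)=tH_0+o(R)$ for $t\le T$, and $f(a_T)a_{-T}\sim_T1$.*

*Proof.* For the first claim, apply Lemma 10 and Proposition 6 to $|\mathrm{ht} f(a_t)-tH_0|$. Along the Lipschitz path $f(a_t)$, the $N$-coordinate then has increments of size $e^{o(R)}$. As $N$ is nilpotent, that coordinate has size $e^{o(R)}$. So the increments in $V^i$ have size at most $e^{s_iT+o(R)}$, and those in $V_0$ are bounded. $\square$

### 4.2. Most of a ball goes into a ball

**Lemma 12.** *Let $x,x'\in CV(T)N_1$ be random points, with any joint law with $f$. If $f_x$ and $f_{x'}$ are $T$-spread, then $f(x)\sim_Tf(x')$.*

*Proof.* First let $f$ be $T$-spread, and take independent uniform $n\in N_1$ and $e\in E(T)$. The points $na_T$ and $nea_T$ are a bounded distance apart. Lemma 11, applied to $f_n$ and $f_{ne}$, gives $f(n\cdot e)\sim_T1$, where $n\cdot e\in V_1$ denotes the linear action.

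Take $\dim V$ independent copies $(n_l,e_l)$. Almost surely the spaces $n_l\cdot E$ span $V_1$. So $\sum n_l\cdot e_l$ has, after rescaling, a fixed symmetric absolutely continuous law. On any given ball, some convolution power of this law dominates a positive multiple of Lebesgue measure.

Iterating the first paragraph, we conclude that for any $f$, and for independent uniform $u,u'\in CV(T)$,
$$f(u)\sim_Tf(u').$$
The same holds for pairs $(u,u')$ having bounded density conditional on $f$.

A $T$-spread map is, up to arbitrarily small total variation, of the form $f_u$ with $u$ uniform in $cV(T)$. So it satisfies $f(w)\sim_T1$ whenever $w$ has bounded conditional density on $CV(T)$.

Apply this to $f_x$. It gives $f(x)\sim_Tf(u)$ for $u$ uniform in $V(T)$ and independent of everything else. The same holds for $x'$. $\square$

**Lemma 13 (Overlaps).** *There is $C_1$ such that if $f$ is $2T$-spread and $g\in V_0NA$ has length at most $T/C_1$, then*
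$$h(\kappa f(g))\le h(\kappa g)+o(R).$$

*Proof.* The set $I_g=V(T)\cap g\cdot V(T)$ has volume comparable to $|V(T)|e^{-h(\kappa g)}$. Let $u$ be uniform in $I_g$. Both $f$ and $f_g$ are $T$-spread, so Lemma 12 gives $f(u)\sim_T1$ and $f(ug)\sim_Tf(g)$.

The $V_1$-coordinates of $f(u)$ and $f(ug)$ differ by at most $e^{C|g|+o(R)}$. The $V_1$-coordinate of $f(g)$ satisfies the same bound. For large $C_1$ these errors lie in $I_{f(g)}$. So $f(u)\in(e^{o(R)}I_{f(g)})B(o(R))$, and counting gives $|I_g|\le e^{o(R)}|I_{f(g)}|$. $\square$

### 4.3. Exceptional directions

**Lemma 14.** *If $f$ is $V_1$-typical up to time $T$, then $\chi(\mathrm{ht} f(a_T))\le T\chi(H_0)+o(R)$.*

*Proof.* We show that the slope of each ergodic $VA$-invariant measure satisfies $DH_0\in WH_0$. Since $\chi$ is dominant, the result then follows from Lemma 10, applied to the positive part of $\chi(\mathrm{ht} f(a_t))-t\chi(H_0)$.

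So let $f$ have such a law. It is spread at every scale.

*Step 1: $D$ is orthogonal.* Lemma 13 gives $h\circ D\le h$. For the reverse inequality, let $u$ be uniform in the image under $a^{RH}$ of the unit ball of $\bigoplus_{\mu(H)>0}V_\mu$. The points $ua^{RH}$ and $a^{RH}$ are a bounded distance apart. By Lemma 5, applied to $f$ and $f_u$,
$$f(u)\in u_f\,a^{RDH}B(o(R))\,a^{-RDH}B(o(R)).$$
By Lemma 12, $pf(u)$ is within $o(R)$ of $o$. The part of the displayed set with this property is covered by $e^{Rh(DH)+o(R)}$ unit balls. Covering half of the possible $u$ needs at least $ce^{Rh(H)}$ balls. So $h\circ D=h$, and $D$ is orthogonal.

Apply Lemma 10 to the positive part of $d(o,pf(a^{tH}))-t|H|$. Recentering, and precomposing with an element of $K$, both preserve $V_1$-invariance of the law. Hence for deterministic $y,y'$ of length $O(R)$ in $NA$,
$$d(pf(y),pf(y'))\le d(py,py')+o(R).\tag{13}$$

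*Step 2: $D$ permutes the walls.* Suppose that $H$ is a unit vector killed by a positive root $\alpha$, and that $DH$ is regular. Let $n$ be uniform on a segment of length $e^R$, centered at the identity, in a one-parameter subgroup of root $-\alpha$.

The parallel set of $a^{\mathbf RH}o$ splits as a product. So for fixed $M$,
$$d(no,a^{\pm MRH}o)\le MR+CR/M.$$
Let $b_\pm$ be the two Busemann functions of the regular geodesic $p(u_fa^{tDH})$, normalized to vanish at $t=0$. By (13) and Lemma 5,
$$(b_++b_-)(pf(n))\le CR/M+o(R).$$

The function $b_++b_-$ is convex, vanishes exactly on a flat, and is invariant under the translations of that flat. It therefore grows at least linearly away from the flat. So $pf(n)$ lies in a union of $e^{CR/M+o(R)}$ unit balls depending only on $f$.

Let $T$ be a large multiple of $R$, and let $u$ be uniform in $V(T)$. By Lemma 12, $pf(un)$ is within $o(R)$ of $pf(n)$. Also $f(un)$ is within $CR$ of $f(u)\in\mathcal W(T)$, so its $V_1$-coordinate lies in $V(T+o(R))$. Thus most of the points $f(un)$ are covered by $|V(T)|e^{CR/M+o(R)}$ unit balls. The corresponding points $un$ need $c|V(T)|e^R$ balls. For large $M$ this is a contradiction.

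So $D$ is orthogonal and permutes the chambers. Therefore it permutes their centers. $\square$

### 4.4. The sub-mean-value inequality

**Lemma 15.** *There is $C_2$ with the following property. Let $f$ be $T$-spread and $\varepsilon\le T/C_2$. Let $n\in N_1$ and $e\in E(T+\varepsilon)$ be uniform, with $f,n,e$ independent. Then*
$$\mathbf E\,\chi(\mathrm{ht} f(n\cdot e))\ge-o(R).$$

*Proof.* We follow the ray $na_t$ until time $T+\varepsilon$, when it is within a bounded distance of the ray $nea_t$. We then return along the second ray. The difficulty is the interval $[T,T+\varepsilon]$ of the first ray, where Lemma 11 does not apply.

*Step 1: Four typical rays.* Put $\tau=T/2$, $f'=f_{na_\tau}$, and $e'=a_{-\tau}ea_\tau$. Then $e'$ is uniform in $E(\tau+\varepsilon)$.

The weights of $V'\cap V^i$ take values less than $s_i$ at $H_0$. So for large $C_2$, conjugation by $a_\tau$ carries $CV'(\tau+\varepsilon)$ into $o(1)V(T)$. It follows that $f'$ is $\tau$-spread, and is almost invariant under $N$ and $CV'(\tau+\varepsilon)$. Hence $f'_{e'}$ is $(\tau+\varepsilon)$-spread. It is also almost $N$-invariant, because $[N,E]\subset V'$.

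Let $y$ be independent and uniform in $N_1V'(\tau)\subset U'$. Then $f'_y$ has asymptotically the same law as $f'$. Apply Lemmas 11 and 12 to $f'$ and $f'_y$ at scale $\tau$, and to $f'_{e'}$ and $f'_{ye'}$ at scale $\tau+\varepsilon$. The points $e'a_{\tau+\varepsilon}$ and $a_{\tau+\varepsilon}$ are a bounded distance apart. So for both $t=\tau$ and $t=\tau+\varepsilon$ we obtain
$$f'(ya_t)\in f'(a_t)\,a_{-t}\mathcal W(t)a_t.\tag{14}$$

*Step 2: Comparing Haar measures.* Put
$$b=f'(a_\tau)^{-1}f'(a_{\tau+\varepsilon})\in B(C\varepsilon),\qquad \Theta=U'\cap a_{-\tau}\mathcal W(\tau)a_\tau.$$
The set $\Theta$ has Haar measure at most $|V'(\tau)|e^{\tau\chi(H_0)+o(R)}$ in $U'$. It is closed under products, up to changing the $o(R)$. For large $C_2$ it contains $U'\cap B(C\varepsilon)$.

Elements of $a_{-t}\mathcal W(t)a_t$ have $E$-coordinate of size $e^{o(R)}$. So this set lies in $U'B(o(R))$, and for $t=\tau$ it lies in $\Theta B(o(R))$. By (14) for $t=\tau+\varepsilon$,
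$$f'(ya_{\tau+\varepsilon})\in f'(a_\tau)\,b\,g\,B(o(R))\quad\text{for some }g\in U'.$$
By (14) for $t=\tau$, the same point lies in $f'(a_\tau)\Theta B(C\varepsilon)$. Therefore $bgb^{-1}\in U'\cap\Theta B(C\varepsilon)\subset\Theta$.

Thus most of the points $f'(ya_{\tau+\varepsilon})$ lie in a translate of $(b^{-1}\Theta b)B(o(R))$. The set $b^{-1}\Theta b$ absorbs the unit ball of $U'$. So these points are covered by
$$|V'(\tau)|\,e^{\tau\chi(H_0)+\chi(\mathrm{ht}\,b)+o(R)}$$
unit balls. The corresponding points $ya_{\tau+\varepsilon}$ need at least $c|V'(\tau)|e^{(\tau+\varepsilon)\chi(H_0)}$ balls. Hence
$$\chi(\mathrm{ht}\,b)\ge\varepsilon\chi(H_0)-o(R).$$

*Step 3: Returning.* Lemma 11 gives $\mathrm{ht} f(na_T)=TH_0+o(R)$. Together with Step 2, this gives
$$\chi(\mathrm{ht} f(nea_{T+\varepsilon}))\ge(T+\varepsilon)\chi(H_0)-o(R).$$
By Step 1, $f_{ne}$ is $V_1$-typical up to time $T+\varepsilon$. So by Lemma 14 the left side is at most $\chi(\mathrm{ht} f(ne))+(T+\varepsilon)\chi(H_0)+o(R)$.

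The points $ne$ and $n\cdot e$ are a bounded distance apart. All the quantities are $O(R)$, so we may take expectations. $\square$

### 4.5. Proof of Theorem 1

*Step 1: Cosets of $V_1$.* Let $f\in Z$ be a deterministic sequence, and fix $T$. By Lemma 12 there is $x_*\in X$ such that $pf(u)$ is within $o(R)$ of $x_*$ for uniform $u\in V(T)$. We claim that $d(o,x_*)=o(R)$. After composing $f$ with an element of $K$, we may assume $x_*=a^{-H}o$ with $H\in\mathfrak a^+$.

Fix a small $T_0$, and choose $\varepsilon\le T_0/C_2$ dividing $T-T_0$. Start with $x$ uniform in $V(T_0)$. Then $f_x$ is $T_0$-spread and $|\mathrm{ht} f(x)|\le CT_0$.

Add to $x$, one at a time, $\dim V$ independent vectors $n\cdot e$ with $e\in E(T_0+\varepsilon)$. By Lemma 15, each addition lowers $\mathbf E\chi(\mathrm{ht} f(x))$ by at most $o(R)$. Afterwards $f_x$ is $(T_0+\varepsilon)$-spread. Repeat this a bounded number of times, until $x\in CV(T)$ and $f_x$ is $T$-spread.

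Now $pf(x)$ is within $o(R)$ of $x_*$, by Lemma 12. Hence $\chi(H)\le CT_0+o(R)$. As $T_0/R$ is arbitrary and $\chi(H)\ge c|H|$, the claim follows.

For a deterministic $v\in V(T)$, apply the claim to both $f$ and $f_v$. Since $f(v+u)\sim_Tf(u)$, we obtain $d(o,pf(v))=o(R)$.

*Step 2: Cosets of $V$.* Let $v_0\in V_0$ have length $O(R)$. Let $u$ be uniform in $V(2T)$, with $T/R$ large. By Lemma 13, $pf(u)$ and $pf(u+v_0)$ are within $o(R)$ of each other. By Step 1, so are $pf(o)$ and $pf(v_0)$.

All sequences were arbitrary. So for each $\gamma>0$ there is $C_\gamma$ such that every $f\in\mathcal Q$ satisfies
$$d(pf(y),pf(y'))\le\gamma\,d(y,y')+C_\gamma\qquad\text{whenever }py=py'.\tag{15}$$
The same holds for $\bar f$.

*Step 3: From sublinear to bounded.* For $v\in V$, let $\phi_v(x)=pf(v,x)$. These maps $X\to X$ are uniformly Lipschitz.

Given $x,x'$, put $d=d(x,x')$ and $d'=d(\phi_vx,\phi_vx')$. Move $f(v,x')$ a distance $d'$ into the fiber of $f(v,x)$, and apply (15) to $\bar f$. This gives
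$$d\le Cd'+\gamma(Cd+d')+C_\gamma+C.$$
So the $\phi_v$ are uniform quasi-isometric embeddings. By the packing theorem of [FS96], they are uniform quasi-isometries.

By (15) again, $d(\phi_vx,\phi_0x)=o(d(o,x))$ for each fixed $v$. Thus $\phi_0^{-1}\phi_v$ has sublinear displacement.

In rank one, such a map fixes $\partial X$ pointwise. By the Morse lemma it is then within a uniform distance of the identity. In higher rank, it is within a uniform distance of an isometry, by Kleiner and Leeb [KL97]. That isometry fixes $\partial X$ pointwise, so it is the identity. Theorem 1 follows, with $\phi=\phi_0$. $\square$

## 5. Application: Finitely generated groups

We use the following known theorem: every cobounded quasi-action on an irreducible symmetric space of noncompact type is quasiconjugate to an isometric action on that space. It combines work of many authors; see [KL09] and [MSW03, §2.1].

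*Proof of Theorem 2.* By [KL01] we may assume that $V$ is nontrivial. The group $\Gamma$ quasi-acts properly and coboundedly on $Y$. Write $\gamma\cdot o=(v(\gamma),x(\gamma))$.

By Theorem 1 the quasi-action descends to $X$. So there are a homomorphism $\varrho\colon\Gamma\to\mathrm{Isom}(X)$ and a quasi-isometry of $X$ carrying each $x(\gamma)$ uniformly close to $\varrho(\gamma)o$. Let $Q$ be the closure of $\varrho(\Gamma)$. It is cocompact.

*Step 1: $Q$ is discrete or open.* Consider the measures
$$\mu_\rho=\rho^{-n}\sum_{|v(\gamma)|\le\rho}\delta_{\varrho(\gamma)}.$$
The orbit of $\Gamma$ is a net in $Y$ of bounded multiplicity, and all fibers induce the same Lebesgue measure on $V$. So for a large compact neighborhood $O$ of the identity, and each $q\in Q$, the numbers $\mu_\rho(qO)$ eventually lie between two positive constants independent of $q$.

Let $\mu$ be a subsequential limit. For fixed $s\in\Gamma$, the difference $v(\gamma s)-v(\gamma)$ is bounded while $\varrho(\gamma)$ stays in a compact set. Hence $\mu$ is right invariant, and it is a right Haar measure on $Q$.

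The bounds on $\mu(qO)$ show that $Q$ is unimodular. Being cocompact, it has finite covolume. By Borel density its Lie algebra is an ideal, so $Q$ is discrete or open.

*Step 2: $Q$ is discrete.* Suppose it is open. Breuillard and Gelander [BG03] proved that a dense subgroup of a connected semisimple Lie group contains a dense free subgroup. So there are $s_1,s_2\in\Gamma$ which freely generate a free group and have images arbitrarily close to the identity.

Fix a nonzero $\theta\in C_c(Q)$, and put $F_\rho(\gamma)=\theta(\varrho(\gamma))1_{|v(\gamma)|\le\rho}$. Along our subsequence,
$$\frac{\|F_\rho(\cdot\,s_i)-F_\rho\|_{\ell^2(\Gamma)}}{\|F_\rho\|_{\ell^2(\Gamma)}}\longrightarrow\frac{\|\theta(\cdot\,\varrho(s_i))-\theta\|_{L^2(\mu)}}{\|\theta\|_{L^2(\mu)}}.$$
The right side can be made arbitrarily small. This contradicts the spectral gap of the regular representation of the free group of rank two.

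So $Q=\varrho(\Gamma)$ is a cocompact lattice. The orbit of $\Gamma_0=\ker\varrho$ is at finite Hausdorff distance from a fiber. Hence $\Gamma_0$ is finitely generated and quasi-isometric to $\mathbf R^n$. By the theorems of Gromov and Pansu, it is virtually $\mathbf Z^n$.

*Step 3: Centralizers.* Let $\mathbf Z^n<\Gamma_0$ have finite index. For each $\gamma$, the map $z\mapsto v(\gamma z)$ is a quasi-isometry from $\mathbf Z^n$ to $V$ with the norm of the fiber over $x(\gamma)$. Its constants do not depend on $\gamma$.

If $\gamma$ centralizes $\mathbf Z^n$, this map is at finite distance from $z\mapsto v(z)$. So the norms over $x(\gamma)$ and over $o$ are uniformly equivalent. As $V$ is nontrivial, this confines $x(\gamma)$ to a bounded set. The centralizer therefore has finite image in $Q$. $\square$

*Proof of Corollary 3.* We use Margulis superrigidity [Mar91]. On a finite index subgroup of $Q_0$, the representation on $\mathbf R^n$ is the product of two commuting representations. One has bounded image, and the other extends continuously to a finite cover $L$ of $\mathrm{Isom}(X)^0$. So a finite index subgroup of $\mathbf Z^n\rtimes Q_0$ acts properly and cocompactly on the corresponding space $Y$. Apply Theorem 2. $\square$

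*Proof of Corollary 4.* Suppose $\Gamma$ were such a group. Choose a characteristic finite index subgroup $\mathbf Z^n<\Gamma_0$. By Theorem 2, the image of $\Gamma$ in $\mathrm{GL}_n(\mathbf Z)$ agrees with $Q$ up to finite kernels. So its rational cohomological dimension is $\dim X=n(n+1)/2-1$. But that of $\mathrm{GL}_n(\mathbf Z)$ is the smaller number $n(n-1)/2$, by [BS73]. $\square$
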